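\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\tri}{|\!|\!|}
\newcommand{\rd}{{\rm d}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bq}{{\bf q}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\cC}{{\cal C}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\negl}{\operatorname{negl}}

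\begin{document}

\title{Derivation of the Gross-Pitaevskii Equation for Hard Spheres\\
and General Repulsive Interactions, Uniformly in Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ bosons in $\bR^3$ interact through the pair potential
$N^2V(N(x_i-x_j))$, where $V$ is any even measurable function with values in
$[0,\infty]$ and finite scattering length. Hard spheres are included. Assume
that the initial state has bounded energy per particle and that its
one-particle density matrix converges to a rank one projection. We prove that
the $k$-particle density matrices follow the Gross-Pitaevskii equation in
trace norm, uniformly for all times $t\in\bR$. We also obtain a power law rate
of convergence. It holds for every $H^1$ orbital, and it does not require the
energy to be close to the Gross-Pitaevskii energy. The rate is uniform in time
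if the orbital has finite variance.
\end{abstract}

\section{Introduction}

In a dilute Bose gas at very low temperature almost all particles occupy a
single orbital. According to the theory of Gross and Pitaevskii, this orbital
solves the {\it Gross-Pitaevskii (GP) equation}
\begin{equation}\label{GP}
i\partial_t\ph_t=-\Delta\ph_t+8\pi a_0|\ph_t|^2\ph_t ,
\end{equation}
in which the interaction appears only through its scattering length $a_0$. The
shape of a repulsive potential should therefore be irrelevant. In particular
the theory should apply to the classical model of the subject, the gas of hard
spheres.

For ground states this is well understood. Dyson's bounds \cite{Dy} concern
hard spheres. The derivation of the GP energy by Lieb, Seiringer and Yngvason
\cite{LSY} and the proof of condensation by Lieb and Seiringer \cite{LS} both
allow hard cores.

The time dependent equation was first derived by Erd\H os, Schlein and Yau
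\cite{ESY1}, for small, smooth, radial potentials with compact support. Their
theorem has since been extended in several directions, which we review in
Section \ref{sec:main}. To our knowledge, all of these derivations require an
integrable potential. There is a reason for this. The time derivative of an
observable involves its commutator with the potential, and for a hard core
this commutator does not exist.

In this paper we derive \eqref{GP} for every repulsive potential with finite
scattering length. The initial state is only assumed to be a condensate with
bounded energy per particle, and the convergence is uniform on the whole time
axis. The proof is quantitative, and its constants do not depend on the shape
of the potential.

\section{The Main Results}\label{sec:main}

Let $V:\bR^3\to[0,\infty]$ be measurable and even. We use the convention
$\infty\cdot0=0$ and write $\dot H^1=\{w\in L^6:\nabla w\in L^2\}$. The
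scattering length $a$ of $V$ is defined by
\begin{equation}\label{scat}
8\pi a=\inf_{w\in\dot H^1}\int 2|\nabla w|^2+V|1-w|^2 .
\end{equation}
If $a<\infty$, there is a unique minimizer $w$, and $\mu:=-2\Delta w$ is an
even nonnegative measure of total mass $8\pi a$ (Appendix \ref{app}). For
bounded $V$ it has density $V(1-w)$. For a hard sphere it is a uniform measure
on the sphere.

For each $N$, let $V_N$ be such a potential, with scattering length
$a_N<\infty$ and measure $\mu_N$. We fix $a_0\ge0$ and put
\begin{equation}\label{epsN}
\eps_N:=\frac1N+\sup_{\xi\in\bR^3}\frac{|N\wh\mu_N(\xi)-8\pi a_0|}{1+|\xi|},
\qquad \wh\mu_N(\xi)=\int e^{-i\xi\cdot x}\rd\mu_N(x).
\end{equation}
Our only assumption on the interaction is $\eps_N\to0$. It holds in the GP
scaling
\[
V_N(x)=N^2V(Nx)
\]
for {\it every} $V$ with finite scattering length $a_0$, because then
$N\wh\mu_N(\xi)=\wh\mu(\xi/N)$. If $V$ has compact support, then
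$\eps_N\le C/N$. The assumption also holds whenever $Na_N\to a_0$ and the
support of $V_N$ shrinks to the origin.

The Hamiltonian $H_N$ is defined by the closed quadratic form
\begin{equation}
Q(\psi,\psi)=\sum_{j=1}^N\int|\nabla_j\psi|^2
+\sum_{i<j}\int V_N(x_i-x_j)|\psi|^2 .
\end{equation}
Its domain $\cQ_N$ consists of the permutation symmetric
$\psi\in H^1(\bR^{3N})$ for which the form is finite. The operator $H_N$ is
self-adjoint on the closure $\cH_N$ of $\cQ_N$ in $L^2_s(\bR^{3N})$. For hard
spheres it is the Dirichlet Laplacian on the allowed configurations.

Given a normalized $\psi_N\in\cH_N$, let $\gamma^{(k)}_{N,t}$ be the
$k$-particle marginal of $\psi_{N,t}=e^{-itH_N}\psi_N$, with trace one. Let
$\ph_t$ solve \eqref{GP} with normalized initial datum $\ph$. The depletion
of the condensate is
\[
\alpha_N(t):=1-\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra .
\]
It controls all marginals through the standard inequality
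\begin{equation}\label{trace}
\tr\big|\gamma^{(k)}_{N,t}-|\ph_t\ra\la\ph_t|^{\otimes k}\big|
\le2\sqrt{k\,\alpha_N(t)} .
\end{equation}

\begin{theorem}\label{thm1}
Suppose that $\eps_N\to0$. Let $\psi_N\in\cQ_N$ be normalized, with
$Q(\psi_N,\psi_N)\le CN$. Assume that
$\gamma^{(1)}_{N,0}\to|\ph\ra\la\ph|$ in the weak* topology, for some
normalized $\ph\in L^2(\bR^3)$. Then $\ph\in H^1(\bR^3)$ and, for every
$k\ge1$,
\[
\lim_{N\to\infty}\ \sup_{t\in\bR}\
\tr\big|\gamma^{(k)}_{N,t}-|\ph_t\ra\la\ph_t|^{\otimes k}\big|=0 .
\]
\end{theorem}

The second theorem is an estimate at fixed $N$.

\begin{theorem}\label{thm2}
There is a universal constant $\kappa>0$ with the following property. Let
$\ph\in H^1(\bR^3)$ and $\psi_N\in\cQ_N$ be normalized, and suppose that
$Q(\psi_N,\psi_N)\le EN$ with $E\ge1$. Then, for all $t\in\bR$,
\begin{equation}\label{rate1}
\alpha_N(t)\le CE\,(1+|t|)\,\big(\alpha_N(0)+\eps_N\big)^\kappa ,
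\end{equation}
where $C$ depends only on $a_0$ and $\|\ph\|_{H^1}$. If moreover
$|x|\ph\in L^2$, then
\begin{equation}\label{rate2}
\sup_{t\in\bR}\alpha_N(t)\le CE\,\big(\alpha_N(0)+\eps_N\big)^\kappa ,
\end{equation}
where $C$ also depends on $\||x|\ph\|$.
\end{theorem}

Thus the energy per particle may even diverge like a small negative power of
$\alpha_N(0)+\eps_N$. A product state has infinite energy when there is a hard
core, but it is covered as well.

\begin{corollary}\label{cor}
Let $\ph\in H^1(\bR^3)$ be normalized and let $\eps_N\to0$. For large $N$, let
$\psi_N$ be the normalized projection of $\ph^{\otimes N}$ onto $\cH_N$. Then
the conclusion of Theorem \ref{thm1} holds, and
$\alpha_N(t)\le C(1+|t|)\eps_N^\kappa$. If $|x|\ph\in L^2$, the factor $1+|t|$
can be omitted.
\end{corollary}

By \cite{LSY,LS}, the ground state of a trapped hard sphere gas satisfies the
assumptions of Theorem \ref{thm1}. Its expansion after the trap is released is
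therefore governed by \eqref{GP} for all times.

\medskip

We next compare these statements with earlier work. The main theorems of
\cite{ESY1} give convergence at fixed $t$. The same authors removed the
smallness assumption in \cite{ESY2}, where the initial data are as in Theorem
\ref{thm1} and $0\le V(x)\le C(1+|x|)^{-\sigma}$ with $\sigma>5$. Theorem
\ref{thm1} contains these results.

Rates of convergence were obtained by Pickl \cite{P} and by Benedikter, de
Oliveira and Schlein \cite{BDS}. Brennecke and Schlein \cite{BS} proved the
optimal rate $N^{-1}$ for $V\in L^3$. Brennecke and Kroschinsky \cite{BK}
extended it to $V\in L^1$. Both papers assume that $V$ is radial with compact
support, that $\ph\in H^4$, and that the energy per particle converges to the
GP energy. Their constants grow double exponentially in time. A norm
approximation was given in \cite{COS}.

Estimates that are uniform in time appear in \cite{P}, for regular decaying
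solutions, and in \cite{DL}, for softer scalings. Chong, Lee and Sun
\cite{CLS} proved such an estimate for specially correlated states in Fock
space. They also treat a hard core limit, in which the strength of a finite
potential diverges with $N$. For scalings softer than GP, Chen and Holmer
\cite{CH} obtained rates for $H^1$ data.

\medskip

Two questions are not settled here. First, our exponent $\kappa$ is very
small. For the potentials and data treated in \cite{BS,BK}, those papers give
a much better dependence on $N$, and we do not prove the rate $N^{-1}$ for
hard spheres. Second, we weaken the energy condition but do not remove it. By
Corollary \ref{cor} and a diagonal argument, removing it would show that the
flow of \eqref{GP} is continuous, up to a phase, in the $L^2$ topology on
normalized $H^1$ data. This topology is supercritical, and we do not know
whether such continuity holds.

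\section{The Dressed Heisenberg Equation}\label{sec:dress}

{F}rom now on we assume $N\ge8$ and $\eps_N\le1$, so that $a_N\le C/N$. Let
$w$ be the minimizer of \eqref{scat} for $V_N$, and let $f=1-w$. We truncate
$f$ according to its values, rather than in space. For $0<s\le1/2$, put
\begin{equation}\label{fs}
f_s:=\min\Big\{1,\frac f{1-s}\Big\},\qquad S:=\{w>s\}.
\end{equation}
The function $f_s$ vanishes wherever $f$ does, and it equals one outside $S$.
Lemma \ref{lm:scat} shows that $|S|\le C(Ns)^{-3}$. Unless stated otherwise,
$s=N^{-1/3}$.

Let $A$ be an operator on $L^2(\bR^3)$, and let $A_j$ be its action on the
$j$-th particle. We define the average of $A$ and its dressed version by
\begin{equation}
\wh A:=\frac1N\sum_{j=1}^NA_j,\qquad
B:=\frac1N\sum_{j=1}^NF_jA_jF_j,\qquad
F_j:=\prod_{k\ne j}f_s(x_j-x_k),
\end{equation}
and we write $F=F_1$. Products of this kind go back to Jastrow \cite{J} and
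Dyson \cite{Dy}; see \cite{BBCOS} for a recent use with hard spheres. Our use
of them resembles the oscillating test functions of Cioranescu and Murat
\cite{CM}. Unlike $\wh A$, the operator $B$ respects the hard core, so its
commutator with $H_N$ makes sense as the form
\[
\cC_A(\psi',\psi):=Q(\psi',B\psi)-Q(B^*\psi',\psi).
\]
We use the norms
\begin{gather*}
\|\psi\|_\cQ^2:=\|\psi\|^2+N^{-1}Q(\psi,\psi),\qquad
\tri A\tri:=\|A\|_{L^2\to H^3}+\|A^*\|_{L^2\to H^3},\\
\|A\|_*:=\|A\|_{L^2\to W^{1,\infty}}+\|A^*\|_{L^2\to W^{1,\infty}}
\le C\tri A\tri .
\end{gather*}
For $0<\delta\le1$, let
\[
g_\delta:=e^{\delta^2\Delta}(N\mu_N),\qquad
W_i:=\frac1N\sum_{j\ne i}g_\delta(x_i-x_j).
\]
The function $g_\delta$ is even and nonnegative, and
$\|g_\delta\|_r\le C\delta^{-3+3/r}$. The basic fact is that dressed
observables evolve as if the interaction were the smooth mean field $W_i$.

\begin{proposition}[Commutator estimate]\label{prop:comm}
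Let $\tri A\tri<\infty$ and $N^{-1/3}\le\delta\le1$. Then $B$ and $B^*$ map
$\cQ_N$ into itself and, for $\psi,\psi'\in\cQ_N$,
\begin{multline}\label{comm}
\Big|\cC_A(\psi',\psi)-\la F\psi',[-\Delta_1,A_1]F\psi\ra
-\la\psi',(W_1A_1F-FA_1W_1)\psi\ra\Big|\\
\le C\sqrt\delta\,\|A\|_*\|\psi'\|_\cQ\|\psi\|_\cQ .
\end{multline}
\end{proposition}

The proof is in Section \ref{sec:comm}. We record some consequences. By the
H\"older and Sobolev inequalities,
\begin{equation}\label{sob}
\int_{y+S}|h|^2\le C|S|^{2/3}\|\nabla h\|^2\le CN^{-4/3}\|\nabla h\|^2
\qquad(y\in\bR^3).
\end{equation}
Since $(1-F)^2\le\sum_{j\ge2}\one_S(x_1-x_j)$, this gives
\begin{equation}\label{undress}
\|(1-F)\chi\|\le CN^{-1/6}\|\nabla_1\chi\|,\qquad
\|(B-\wh A)\psi\|\le CN^{-1/6}\tri A\tri\,\|\psi\|_\cQ .
\end{equation}
We can therefore remove $F$ from \eqref{comm}:
\begin{equation}\label{comm2}
\big|\cC_A(\psi',\psi)-\la\psi',[-\Delta_1+W_1,A_1]\psi\ra\big|
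\le C\big(\sqrt\delta+\delta^{-3}N^{-1/6}\big)\tri A\tri\,
\|\psi'\|_\cQ\|\psi\|_\cQ .
\end{equation}
On the other hand, $\|W_1A_1F\psi\|\le\|g_\delta\|_2\|A\|_*\|\psi\|$, and
likewise for $A^*$. Taking $\delta=1$ in \eqref{comm}, we get
\begin{equation}\label{comm3}
\big|\cC_A(\psi,\psi)-\la F\psi,[-\Delta_1,A_1]F\psi\ra\big|
\le C\|A\|_*\|\psi\|_\cQ^2 .
\end{equation}

A second difficulty remains, and it is visible already for \eqref{GP}. If $v$
is the difference of two solutions, the derivative of $\|v\|_2^2$ contains a
term of size $\int|v|^3$. A bound on the energy controls this term only by
$\|v\|_2^{3/2}$, which is not enough for Gronwall's lemma. The papers
\cite{ESY1,ESY2} rely at this point on a uniqueness theorem for the infinite
hierarchy, while \cite{P,BS,BK} use that the excess energy is small. We show
instead that the cubic term is small on time average. For this we apply to the
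excited particles a version of the interaction Morawetz estimate of
\cite{CKSTT}; see \cite{CPT} for Morawetz identities for the infinite
hierarchy. The quantity that we propagate is a counting functional in the
sense of Pickl \cite{P}.

\medskip

{\it Notation.} We write $p=|\ph_t\ra\la\ph_t|$ and $q=1-p$, so that
$\alpha_N(t)=\|q_1\psi_{N,t}\|^2$. Norms without an index are $L^2$ norms or
operator norms. Constants $C$ may depend on $a_0$ and on a bound for
$\|\ph\|_{H^1}$, and also on $\||x|\ph\|$ where this is assumed finite. They
never depend on $N$, $V_N$, $E$ or $t$. The exponents $m,c>0$ are universal
and may change from line to line.

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

Here we deduce the theorems from Proposition \ref{prop:comm} and the following
stability estimate, which is proved in Sections
\ref{sec:energy}--\ref{sec:stab}.

\begin{proposition}[Stability of the condensate]\label{prop:stab}
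There are universal constants $\kappa_0\in(0,1/2]$ and $m_0\ge1$ such that the
following holds. Let $n$ be an even integer with $2\le n\le\eps_N^{-\kappa_0}$,
and let $1\le L\le n$. Suppose that $\|\psi\|\le1$ and that $\psi$ lies in the
spectral subspace $\{H_N\le LN\}$. Suppose that $\|\ph\|=1$,
$\|\ph\|_{H^1}\le M$ and $\|\ph\|_{H^5}\le Mn^4$. Put
\[
\Phi(t):=\|(1-p_1p_2\cdots p_{2n+1})e^{-itH_N}\psi\|^2 .
\]
Then, for $t\ge0$,
\[
\Phi(t)\le C\Phi(0)+CL^{m_0}(1+t)\,n^{-1/16},
\]
where $C$ depends only on $M$ and $a_0$.
\end{proposition}

It is essential that the coefficient of $\Phi(0)$ is independent of $L$.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By complex conjugation it suffices to treat $t\ge0$. Put
$\beta:=\alpha_N(0)+\eps_N$. Since $\alpha_N\le1$, we may assume that $\beta$
is small.

\medskip

{\it Step 1. Properties of the GP equation.} We use one result on \eqref{GP}
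\cite{GV,CKSTT}; see also \cite[Section 3.6]{T}. For $\ph\in H^1(\bR^3)$ and
$a_0\ge0$ there is a unique global solution in $C(\bR;H^1)$, and
\begin{equation}\label{strich}
\sup_t\|\ph_t\|_{H^1}^2+\int_\bR\|\ph_t\|_{W^{1,6}}^2\,\rd t\le C,
\end{equation}
with $C$ depending only on $\|\ph\|_{H^1}$ and $a_0$. In particular
$\int\|\ph_t\|_\infty^2\rd t\le C$. We have
\[
\big\||u|^2u-|v|^2v\big\|\le C(\|u\|_\infty^2+\|v\|_\infty^2)\|u-v\|,\qquad
\big\||u|^2u\big\|_{H^5}\le C\|u\|_\infty^2\|u\|_{H^5}.
\]
Gronwall's lemma therefore gives, for two solutions bounded in $H^1$,
\begin{equation}\label{nls}
\sup_t\|\ph_t-\wt\ph_t\|\le C\|\ph-\wt\ph\|,\qquad
\sup_t\|\ph_t\|_{H^5}\le C\|\ph\|_{H^5}.
\end{equation}
The nonlinearity belongs to $L^1_tL^2_x$. Hence there is a normalized $\ph_+$
such that
\[
d(T):=\sup_{t\ge T}\|\ph_t-e^{it\Delta}\ph_+\|\to0\qquad(T\to\infty).
\]

Suppose now that $|x|\ph\in L^2$, and let
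$J=x+2it\nabla=e^{it\Delta}xe^{-it\Delta}$. Since
$|J(|u|^2u)|\le3|u|^2|Ju|$, Gronwall's lemma gives $\|J\ph_t\|\le C$.
Sobolev's inequality for $e^{-i|x|^2/4t}\ph_t$ then yields
$\|\ph_t\|_6\le C/t$. Thus in this case
\begin{equation}\label{sigma}
d(T)\le CT^{-2},\qquad \|\ph_+\|_{H^1}+\||x|\ph_+\|\le C .
\end{equation}

\medskip

{\it Step 2. Regularization and bounded times.} Let $n$ be the largest even
integer with $n\le\beta^{-\kappa_0}$, and let $L=n^{1/(32m_0)}$. Then
$\alpha_N(0)\le n^{-2}$. Let $\psi=\one(H_N\le LN)\psi_N$, so that
$\|\psi_N-\psi\|^2\le E/L$. Let $\wt\ph$ be the normalized projection of $\ph$
onto momenta $|\xi|\le n$. Then
\[
\|\wt\ph-\ph\|\le C/n,\qquad\|\wt\ph\|_{H^1}\le C,\qquad
\|\wt\ph\|_{H^5}\le Cn^4 .
\]
We apply Proposition \ref{prop:stab} to $\psi$ and $\wt\ph$, with projections
$\wt p$ and $\wt q$. The inequalities
$\wt q_1\le1-\wt p_1\cdots\wt p_{2n+1}\le\sum_{j\le2n+1}\wt q_j$ and
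\eqref{nls} give
\begin{align*}
\Phi(0)&\le2(2n+1)\|\wt q_1\psi_N\|^2+2E/L\le C(n^{-1}+E/L),\\
\alpha_N(t)&\le C\big(\Phi(t)+E/L+n^{-2}\big).
\end{align*}
With $\kappa_1=\kappa_0/(32m_0)$, we conclude that
\begin{equation}\label{finite}
\alpha_N(t)\le CE(1+t)\beta^{\kappa_1}.
\end{equation}

\medskip

{\it Step 3. Large times.} We use Cook's method from scattering theory. Let
$\phi\in C_0^\infty(\bR^3)$ with $\|\phi\|\le1$, and let
$A_t=|e^{it\Delta}\phi\ra\la e^{it\Delta}\phi|$. Then
$\dot A_t+i[-\Delta,A_t]=0$, and the dispersive estimate gives
$\|A_t\|_*\le Ct^{-3/2}\|\phi\|_{W^{1,1}}$. For $\psi_N\in D(H_N)$ we have
\[
\frac{\rd}{\rd t}\la\psi_{N,t},B_t\psi_{N,t}\ra
=i\cC_{A_t}(\psi_{N,t},\psi_{N,t})
+\la F\psi_{N,t},(\dot A_t)_1F\psi_{N,t}\ra .
\]
By \eqref{comm3}, the right side is at most $CEt^{-3/2}\|\phi\|_{W^{1,1}}$ in
absolute value. The integrated bound extends to all $\psi_N\in\cQ_N$ by
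density. We remove $F$ with the first inequality in \eqref{undress}, and we
compare $A_t$ with $p$. For $t\ge T$ this gives
\[
\alpha_N(t)\le\alpha_N(T)+C\big(d(T)+\|\ph_+-\phi\|\big)
+CE\big(T^{-1/2}\|\phi\|_{W^{1,1}}+N^{-1/6}\big).
\]

\medskip

{\it Step 4. Conclusion.} Choose $T=\beta^{-\kappa_1/2}$ and use
\eqref{finite} on $[0,T]$. We obtain
\begin{equation}\label{all}
\sup_{t\ge0}\alpha_N(t)\le CE\beta^{\kappa_1/4}\big(1+\|\phi\|_{W^{1,1}}\big)
+C\big(d(T)+\|\ph_+-\phi\|\big).
\end{equation}
In the setting of Theorem \ref{thm1}, $\ph\in H^1$ by lower semicontinuity of
the kinetic energy, and $\beta\to0$. We let $N\to\infty$ and then
$\phi\to\ph_+$ in \eqref{all}. Together with \eqref{trace}, this proves Theorem
\ref{thm1}.

If $|x|\ph\in L^2$, we cut off $\ph_+$ at radius
$\rho=\beta^{-\kappa_1/10}$ and mollify it. By \eqref{sigma}, this produces a
$\phi$ with $\|\ph_+-\phi\|\le C/\rho$ and
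$\|\phi\|_{W^{1,1}}\le C\rho^{3/2}$. Now \eqref{finite} and \eqref{all} prove
Theorem \ref{thm2} with $\kappa=\kappa_1/10$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We approximate the product state in norm by a correlated state, as is done in
\cite{LT} for anyons. Take $s=1/2$ in \eqref{fs}, and let
$\psi'=\ph^{\otimes N}\min_{i<j}f_s(x_i-x_j)$. By Lemma \ref{lm:scat},
\begin{align*}
\|\psi'-\ph^{\otimes N}\|^2&\le N^2|S|\,\|\ph\|_4^4\le C/N,\\
Q(\psi',\psi')&\le2N\|\nabla\ph\|^2
+CN^2\|\ph\|_4^4\int\big(|\nabla f_s|^2+V_Nf_s^2\big)\le CN .
\end{align*}
The theorems therefore apply to $\psi'/\|\psi'\|$, whose depletion is at most
$C/N$. This vector is within $CN^{-1/2}$ of $\psi_N$, and the evolution
preserves that distance.
\end{proof}

\section{Proof of Proposition \ref{prop:comm}}\label{sec:comm}

We write $X=(x_2,\dots,x_N)$ and $\one_{ij}=\one_S(x_i-x_j)$. For $j\ge2$, the
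symbols $f_j$, $\nabla f_j$ and $V_j$ denote $f_s$, $\nabla f_s$ and $V_N$
evaluated at $x_1-x_j$. We also put
\[
F^{(j)}=\prod_{k\ne1,j}f_k,\qquad D_j=\nabla_1-\nabla_j .
\]
By homogeneity we may assume $\|\psi\|_\cQ=\|\psi'\|_\cQ=\|A\|_*=1$. By
symmetry, $\|\nabla_j\psi\|\le1$ and $\sum_j\int V_j|\psi|^2\le2$, and the same
holds for $\psi'$.

\medskip

{\it Step 1. The test function.} By Lemma \ref{lm:scat} iii), multiplication by
$F$ preserves $H^1(\bR^{3N})$, and $\|\nabla_j(F\psi)\|\le C$ for $j\ge2$. Let
\[
\Theta:=A_1F\psi,\qquad \zeta(X):=\|\psi(\cdot,X)\|,\qquad
\zeta_j(X):=\|\nabla_j(F\psi)(\cdot,X)\| .
\]
Then $\|\zeta\|+\|\nabla_j\zeta\|+\|\zeta_j\|\le C$. Uniformly in $x_1$,
\begin{equation}\label{Theta}
|\Theta|+|\nabla_1\Theta|\le C\zeta(X),\qquad
|\nabla_j\Theta|\le C\zeta_j(X)\quad(j\ge2).
\end{equation}
The function $F\Theta$ has finite energy. Indeed, it belongs to $H^1$, and
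$\int V_jF^2|\Theta|^2\le C\int V_Nf_s^2<\infty$, while the other potentials
commute with $A_1$. Its symmetrization is $B\psi$, so $B\psi\in\cQ_N$. The same
argument applies to $B^*$.

Let $Q^0$ be the form $Q$ without the potentials $V_2,\dots,V_N$. We shall
prove that
\begin{equation}\label{goal}
\cI:=Q(\psi',F\Theta)-Q^0(F\psi',\Theta)
=\la\psi',W_1\Theta\ra+O(\sqrt\delta).
\end{equation}
Since $A_1$ commutes with everything in $Q^0$ except $\nabla_1$, we have
\[
Q^0(F\psi',A_1F\psi)-Q^0(A_1^*F\psi',F\psi)
=\la F\psi',[-\Delta_1,A_1]F\psi\ra .
\]
Hence \eqref{comm} follows from \eqref{goal} and from the same statement with
$(\psi',\psi,A)$ replaced by $(\psi,\psi',A^*)$.

For $j\ge2$ we have $\nabla_jF=-F^{(j)}\nabla f_j$, while
$\nabla_1F=\sum_jF^{(j)}\nabla f_j$. The product rule gives
\[
\cI=\sum_{j\ge2}\int F^{(j)}\Big[\nabla f_j\cdot
\big(\Theta D_j\ov{\psi'}-\ov{\psi'}D_j\Theta\big)+V_jf_j\ov{\psi'}\Theta\Big]
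=\cI_0-\cI_1-\cI_2,
\]
where
\begin{align*}
\cI_0&=\sum_j\int\nabla f_j\cdot D_j(\ov{\psi'}\Theta)+V_jf_j\ov{\psi'}\Theta,\\
\cI_1&=\sum_j\int(1+F^{(j)})\,\ov{\psi'}\,\nabla f_j\cdot D_j\Theta,\\
\cI_2&=\sum_j\int(1-F^{(j)})\,\Theta\,
\big(\nabla f_j\cdot D_j\ov{\psi'}+V_jf_j\ov{\psi'}\big).
\end{align*}

\medskip

{\it Step 2. The error terms.} The function $\nabla f_s$ vanishes outside $S$,
and $\|\nabla f_s\|^2\le C/N$. By \eqref{sob} and \eqref{Theta},
\[
|\cI_1|\le2\sum_j\|\one_{1j}\psi'\|\,\big\||\nabla f_j|\,D_j\Theta\big\|
\le CN\cdot N^{-2/3}\cdot N^{-1/2}=CN^{-1/6}.
\]

To estimate $\cI_2$, let $\nu_i=\max\{1,\sum_{k\ne i}\one_{ik}\}$. Exchanging
$x_1$ and $x_j$ in each term, we find
\[
\sum_j\int\one_{1j}\,\nu_j^{-1}|\nabla_j\psi'|^2
=\sum_j\int\one_{1j}\,\nu_1^{-1}|\nabla_1\psi'|^2\le1 .
\]
For $i\in\{1,j\}$ we also have
\[
\nu_i(1-F^{(j)})^2\le2\sum_{k\ne1,j}(\one_{1k}+\one_{jk}).
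\]
Apply the Schwarz inequality with weight $\nu_i$ to the terms containing
$\nabla_i\psi'$, and with weight one to the potential term. This yields
\[
|\cI_2|^2\le C\sum_j\sum_{k\ne1,j}\int
\big(|\nabla f_j|^2+V_jf_j^2\big)(\one_{1k}+\one_{jk})\,\zeta(X)^2 .
\]
We use \eqref{sob} in the variable $x_k$ and then integrate over $x_1$. The
result is
\[
|\cI_2|^2\le CN^2\cdot N^{-4/3}\cdot N^{-1}=CN^{-1/3}.
\]

\medskip

{\it Step 3. The main term.} Define
$h_j(y)=\int(\ov{\psi'}\Theta)(x_j+y,X)\,\rd X$. By \eqref{Theta} and the
Schwarz inequality, $h_j\in H^1(\bR^3)$ and $\sum_j\int V_N|h_j|^2\le C$. At
fixed $y=x_1-x_j$, the derivative $(\nabla_1+\nabla_j)(\ov{\psi'}\Theta)$
integrates to zero. Let $r=f_s-f$. The scattering equation \eqref{EL} gives
\[
\cI_0=\sum_j\int2\nabla f_s\cdot\nabla h_j+V_Nf_sh_j
=\sum_j\int2\nabla r\cdot\nabla h_j+V_Nrh_j .
\]
By Lemma \ref{lm:scat} iv), the terms with $V_Nr$ are bounded in total by
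$C(N\int V_Nr^2)^{1/2}\le Cs$.

Let $w^\delta=e^{\delta^2\Delta}w$. Then $-2\Delta w^\delta=g_\delta/N$, and so
$\la\psi',W_1\Theta\ra=\sum_j\int2\nabla w^\delta\cdot\nabla h_j$. With
\[
b:=\nabla(r-w^\delta)=\nabla(w-w^\delta)+\nabla f_s,
\]
it remains to estimate
\[
\Big|\int\sum_jb(x_1-x_j)\cdot\nabla_1(\ov{\psi'}\Theta)\Big|^2
\le C\int\zeta(X)^2\,\Big\|\sum_jb(\cdot-x_j)\Big\|^2\rd X .
\]
Expand the square on the right. The off-diagonal terms are functions of
$x_j-x_k$ whose $L^{3/2}$ norm is at most $\|b\|_{6/5}^2$, by Young's
inequality. Sobolev's inequality for $\zeta$ therefore bounds the right side by
\begin{equation}\label{bb}
CN\|b\|_2^2+CN^2\|b\|_{6/5}^2 .
\end{equation}

Let $\Gamma(x)=1/(8\pi|x|)$, so that $w=\Gamma*\mu_N$. By Newton's theorem,
$\nabla(\Gamma-e^{\Delta}\Gamma)$ decays rapidly at infinity, and it is
$O(|x|^{-2})$ near the origin. Hence it belongs to $L^{6/5}$. Scaling gives
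\[
\|\nabla(w-w^\delta)\|_{6/5}\le C\delta^{1/2}/N,\qquad
\|\nabla w^\delta\|_2\le C\delta^{-1/2}/N .
\]
Lemma \ref{lm:scat} iv) gives $\|\nabla r\|_2^2\le Cs/N$ and
\[
\|\nabla f_s\|_{6/5}\le|S|^{1/3}\|\nabla f_s\|_2\le CN^{-3/2}/s .
\]
Thus \eqref{bb} is at most $C(s+(N\delta)^{-1}+\delta+(Ns^2)^{-1})\le C\delta$.
This proves \eqref{goal}. \qed

\section{Energy Estimates and the Mean Field Hierarchy}\label{sec:energy}

In Sections \ref{sec:energy}--\ref{sec:stab} we work under the assumptions of
Proposition \ref{prop:stab}. We abbreviate $\psi=\psi_t$, $\ph=\ph_t$ and
$\la O\ra=\la\psi_t,O\psi_t\ra$. By \eqref{nls} and \eqref{GP},
$\|\ph\|_{H^5}\le Cn^4$ and $\|\dot\ph\|_{H^3}\le Cn^{12}$.

All smoothing lengths and momentum cutoffs below lie between $n^{-10^5}$ and
$n^{10^5}$. We call a number, vector or operator {\it negligible} if its norm
is at most $Cn^m\eps_N^c$. Such a term is denoted by $\negl$, and $\approx$
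means equality up to a negligible term. Only finitely many pairs $(m,c)$ occur.
We can therefore fix $\kappa_0$ so small that every negligible term is at most
$Cn^{-10}$, that $N\ge4n$, and that all smoothing lengths exceed $N^{-1/6}$. We
write $U\lesssim U'$ for $U\le CL^mU'$.

For a configuration $\bx=(x_1,\dots,x_N)$, we define the mean field and its
fluctuation by
\[
W^\delta_\bx(z)=\frac1N\sum_{j=1}^Ng_\delta(z-x_j),\qquad
Y^\delta_\bx=W^\delta_\bx-g_\delta*|\ph|^2 .
\]
They give rise to the multiplication operators
\[
Y^\delta_i=Y^\delta_\bx(x_i),\qquad \cY^\delta_r=\|Y^\delta_\bx\|_{L^r},\qquad
\cW=\|W^\delta_\bx\|_{L^3}.
\]
We omit $\delta$ when it is clear. Finally, let
\[
\Pi_k=p_{N-k+1}\cdots p_N,\qquad\Pi_0=1,\qquad\Psi_k=\Pi_k\psi .
\]

Three elementary facts will be used repeatedly.

\medskip

(a) Moving or omitting one particle changes $W_\bx$ by a negligible amount in
$L^r$, for $2\le r\le\infty$. Hence $\cY_r$ commutes, up to negligible errors,
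with any operator of norm at most $n^m$ that acts on at most $3n$ particles. So
does $Y_i$, if the operator does not act on particle $i$. When we integrate
over $x_i$, we may treat $Y_\bx$ as independent of $x_i$. For example, if
$\|\chi\|\le1$, then
\begin{equation}\label{Yp}
\|Y_ip_i\chi\|\le\|\ph\|_\infty\|\cY_2\chi\|+\negl .
\end{equation}

(b) In a product of $k\le3n$ averages over particles, the fraction of terms
with a repeated index is at most $k^2/N$. In an expectation value, such a
product can thus be replaced by the product of $k$ operators acting on distinct
particles, with a negligible error. This applies when the product of the norms
is at most $n^m$, which will always be the case.

\medskip

(c) Let $I,I'$ be disjoint sets of indices with $|I|=d\ge1$ and $|I'|=k$. If
$\chi$ is symmetric in the variables indexed by $I\cup I'$, then
\begin{equation}\label{sym}
\Big\|\prod_{i\in I}q_i\prod_{j\in I'}p_j\,\chi\Big\|^2
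\le\binom{k+d}{d}^{-1}\Big\|\Big(1-\prod_{j\in I\cup I'}p_j\Big)\chi\Big\|^2 .
\end{equation}
Indeed, the different placements of the $d$ factors $q$ give orthogonal vectors
of equal norm. So, in the presence of $n$ projections $p$, each factor $q$
gains $n^{-1/2}$.

\subsection{Energy Estimates}

Let $R=(1+H_N/N)^{-1}$, extended by zero to all of $L^2_s(\bR^{3N})$. Fix a
smooth function $0\le\theta_0\le1$ that vanishes on $(-\infty,1/4]$ and equals
one on $[1/2,\infty)$. Put $\theta=\theta_0(LR)$. Then
\begin{equation}\label{theta}
\theta\psi=\psi,\qquad\|\theta u\|_\cQ^2\le4L\|u\|^2,\qquad
\|[\theta,U]\|\le CL\|[R,U]\| .
\end{equation}
The last bound follows from the Fourier representation of $\theta_0'$.

\begin{lemma}\label{lm:energy}
Let $r\in\{2,3\}$.
\begin{itemize}
\item[i)] If $\tri A\tri\le n^m$, then $[\theta,\wh A]\approx0$. Moreover
$[\theta,\cY_r]\approx0$ and $[\theta,\cW]\approx0$.
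\item[ii)] For $k\le2n$, we have $\|\cY_r\Psi_k\|\le CL$.
\item[iii)] Let $P'=\one(|{-i\nabla}|\le K')$ and $k\in\{0,n\}$. Then
\[
\|\cY_r\nabla_1P'_1\Psi_k\|^2\le CL\|\cY_r\Psi_k\|^2+\negl .
\]
\end{itemize}
\end{lemma}

\begin{proof}
i) Suppose that $U$ is bounded and that $U$ and $U^*$ preserve $\cQ_N$. Then
\[
\la u',[U,R]u\ra=N^{-1}\big(Q(Ru',URu)-Q(U^*Ru',Ru)\big),
\]
and $\|Ru\|_\cQ\le\|u\|$. For $U=B$, the bound \eqref{comm2} with $\delta=1$
gives $\|[B,R]\|\le C\tri A\tri/N$. By \eqref{undress},
$\|[B-\wh A,R]\|\le CN^{-1/6}\tri A\tri$.

The functions $U=\cY_r$ and $U=\cW$ are symmetric, bounded and Lipschitz, with
$|\nabla_jU|\le C\delta^{-3}/N$. For them
\[
Q(\chi',U\chi)-Q(U\chi',\chi)=\sum_j\int\nabla_jU\cdot
(\chi\nabla_j\ov{\chi'}-\ov{\chi'}\nabla_j\chi),
\]
so $\|[U,R]\|\le C\delta^{-3}/N$. Now use \eqref{theta}.

ii) Let $W^{(j)}$ be $W_\bx$ without the $j$-th term. Then
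\[
\cW^3=\frac1N\sum_j(g_\delta*W_\bx^2)(x_j)
\le\frac1N\sum_j\big(g_\delta*(W^{(j)})^2\big)(x_j)+\frac C{N\delta^6}.
\]
We divide by $(1+\cW)^2$ and use $x^3/(1+x)^2\ge x-2$ and
$\cW\ge\|W^{(j)}\|_3$. This gives
\[
\cW\le C+\frac1N\sum_jU_j(x_j),\qquad
U_j=\frac{g_\delta*(W^{(j)})^2}{(1+\|W^{(j)}\|_3)^2}.
\]
The function $U_j$ is determined by the particles other than $j$, and
$\|U_j\|_{3/2}\le C$. By Sobolev's inequality in $x_j$, we get
$\la\chi,\cW\chi\ra\le C\|\chi\|_\cQ^2$. Thus $\|\theta\cW\theta\|\le CL$.
Since $\cW\psi\approx\theta\cW\theta\psi$, we obtain $\|\cW\psi\|\le CL$.
Finally, $\|W_\bx\|_1\le C$ and $\ph$ is bounded in $H^1$, so
$\cY_r\le C(1+\cW)$. The claim follows from (a).

iii) Let $T=-\Delta P'$ and $\Xi=\cY_r\,\wh p^{\,k/2}$. By (a) and (b),
\[
\|\cY_r\nabla_1P_1'\Psi_k\|^2\approx\la\Xi\psi,\wh T\,\Xi\psi\ra,\qquad
\|\cY_r\Psi_k\|^2\approx\|\Xi\psi\|^2 .
\]
By i), $\Xi\psi\approx\theta\Xi\psi$. By \eqref{theta},
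$\theta\wh T\theta\le4L$.
\end{proof}

\subsection{The Hierarchy}

Let $h=-\Delta+8\pi a_0|\ph_t|^2$, so that $\dot p+i[h,p]=0$.

\begin{proposition}\label{prop:hier}
Let $k\le3n$ and $O=A^1_1A^2_2\cdots A^k_k$, where the $A^j$ are $C^1$
functions of time in the norm $\tri\cdot\tri$. Assume that $\|A^j\|\le1$,
$\tri A^j\tri\le\Lambda$ and $\tri\dot A^j\tri\le Cn^m$, with
$1\le\Lambda\le Cn^m$. Then, for $|t_1-t_0|\le1$,
\[
\la O\ra\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}
\Big\la\dot O+i\sum_{j=1}^k[h_j+Y^\delta_j,O]\Big\ra\,\rd t
+O(n^9\Lambda\sqrt\delta)+\negl .
\]
\end{proposition}

\begin{proof}
Let $B^j$ be the dressed version of $A^j$, and put
$\wt B^j=\theta B^j\theta$. Then $\|\wt B^j\|\le1$. The commutator
$[H_N,\wt B^j]$ is a bounded operator, and its form is
$\cC_{A^j}(\theta\,\cdot,\theta\,\cdot)$. By \eqref{comm2} and \eqref{theta},
in operator norm,
\[
\partial_t\wt B^j+i[H_N,\wt B^j]=\theta Z^j\theta+O(L\Lambda\sqrt\delta)+\negl,
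\]
where
\[
Z^j=\frac1N\sum_{l=1}^N\big(\dot A^j_l+i[-\Delta_l+W_l,A^j_l]\big).
\]

We differentiate $\la\wt B^1\cdots\wt B^k\ra$ by the Leibniz rule. By
\eqref{undress}, Lemma \ref{lm:energy} i) and $\theta\psi=\psi$, we may replace
each undifferentiated $\wt B^l$ by $\wh{A^l}$ and drop all factors $\theta$.
The errors are negligible and they add up, because the factors have norm at
most one. By (b), we get $\la\wt B^1\cdots\wt B^k\ra\approx\la O\ra$ and
\begin{multline*}
\frac{\rd}{\rd t}\la\wt B^1\cdots\wt B^k\ra
=\la\dot O\ra+i\sum_j\big\la A_1^1\cdots[-\Delta_j+W_j,A^j_j]\cdots A^k_k\big\ra\\
+O(kL\Lambda\sqrt\delta)+\negl .
\end{multline*}
For $l\ne j$ we have $[W_j,A^l_l]\approx0$. Hence the sum may be replaced by
$\sum_j\la[-\Delta_j+W_j,O]\ra$.

Up to a constant, $W_j$ equals $Y_j+(g_\delta*|\ph|^2)(x_j)$. By \eqref{epsN},
$|\wh g_\delta(\xi)-8\pi a_0|\le(\eps_N+C\delta)(1+|\xi|)$, and therefore
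\[
\big\|g_\delta*|\ph|^2-8\pi a_0|\ph|^2\big\|_\infty
\le C(\eps_N+\delta)\big\||\ph|^2\big\|_{H^3}\le Cn^8(\eps_N+\delta).
\]
This completes the proof.
\end{proof}

By symmetry, the proposition applies to any $k$ distinct particles.

\section{The Morawetz Estimate}\label{sec:mor}

Let $\bq=q_1q_2$ and $G_\ell=g_\ell*g_\ell$. The density of close pairs of
excited particles is measured by
\[
\cG_{\ell,k}(t):=\la\bq\Psi_k,G_\ell(x_1-x_2)\,\bq\Psi_k\ra .
\]
We first show that it controls the fluctuations of the mean field.

\begin{lemma}\label{lm:dens}
For $k\le2n$,
\[
\|\cY_2^\ell\Psi_k\|^2\le C\|\ph\|_\infty^2\|q_1\Psi_k\|^2+C\cG_{\ell,k}+\negl .
\]
\end{lemma}

\begin{proof}
Let $u_z(x)=g_\ell(z-x)-(g_\ell*|\ph|^2)(z)$. Then
$Y^\ell_\bx(z)=N^{-1}\sum_ju_z(x_j)$. The last $k$ terms of this sum are
negligible in $L^2(\rd z)$, and $\Psi=\Psi_k$ is symmetric in the remaining
variables. Since $pu_zp=0$, we have $u_z=pu_zq+qu_zp+qu_zq$. If $U=U(z)$ is any
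of these three pieces, then
\[
\int\rd z\,\Big\|\frac1N\sum_{j\le N-k}U_j\Psi\Big\|^2
\le\Big|\int\rd z\,\la U_1\Psi,U_2\Psi\ra\Big|+\negl .
\]

For $U=pu_zq$, the right side is bounded, up to the negligible term, by
\[
\int\rd z\,\|p_1g_\ell(z-x_1)q_1\Psi\|^2
\le\|g_\ell\|_1^2\|\ph\|_\infty^2\|q_1\Psi\|^2,
\]
where we used Young's inequality. The same bound holds for $U=qu_zp$, because
$\la U_1\Psi,U_2\Psi\ra=\la U_2^*\Psi,U_1^*\Psi\ra$. For $U=qu_zq$, the integral
is the expectation in $\bq\Psi$ of the function $\int u_z(x_1)u_z(x_2)\rd z$.
The absolute value of this function is at most
$G_\ell(x_1-x_2)+C\|\ph\|_\infty^2$.
\end{proof}

\begin{proposition}\label{prop:mor}
Let $I$ be a time interval of length one. Let $k\in\{n,2n\}$, $K\ge n^{1/2}$
and $\delta=K^{-70}$. Put $y^2=\int_I\|\cY_2^\delta\Psi_{k-n}\|^2\rd t$. Then
\[
\int_I\cG_{\ell,k}\,\rd t\lesssim
\frac1n\Big(n^{-1/2}+\ell^{-3}K^{-2}+\min\{1,K^{1/2}y\}\Big).
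\]
\end{proposition}

\begin{proof}
{\it Step 1. The multiplier.} Let $\omega_0(x)=-ne^{-|x|/n}$. Direct
computation gives
\begin{gather*}
|\nabla\omega_0|\le1,\qquad|\Delta\omega_0|\le1+\frac2{|x|},\qquad
\nabla^2\omega_0\ge-\frac1n,\\
-\Delta^2\omega_0\ge8\pi\delta_0-\frac4{n^2|x|},\qquad
\|\wh\omega_0\|_1\le Cn ,
\end{gather*}
where $\delta_0$ is the Dirac mass. Put $\omega=G_\ell*\omega_0$. With
$x=x_1-x_2$ and $\nabla_x=(\nabla_1-\nabla_2)/2$, define
\[
\cM:=\frac i2\big[-\Delta_1-\Delta_2,\omega(x)\big]
=-i\big(2\nabla\omega\cdot\nabla_x+\Delta\omega\big).
\]
Then
$i[-\Delta_1-\Delta_2,\cM]=-8\nabla_x\cdot(\nabla^2\omega)\nabla_x
-2\Delta^2\omega$. Write
$\|\chi\|_{12}=\|\chi\|+\|\nabla_1\chi\|+\|\nabla_2\chi\|$. Since $G_\ell\ge0$
and $\|G_\ell\|_1\le C$, Hardy's inequality yields
\begin{equation}\label{M}
\begin{split}
\|\cM\chi\|&\le C\|\chi\|_{12},\\
\la\chi,i[-\Delta_1-\Delta_2,\cM]\chi\ra
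&\ge16\pi\la\chi,G_\ell(x)\chi\ra-Cn^{-1}\|\chi\|_{12}^2 .
\end{split}
\end{equation}

Let $P=\one(|{-i\nabla}|\le K)$, and define
\[
\cM_K=P_1P_2\cM P_1P_2,\qquad O=\bq\cM_K\bq\,\Pi_k,\qquad
\chi=P_1P_2\bq\Psi_k .
\]
We have $\|\nabla_1q_1\psi\|\le\|\nabla_1\psi\|+\|\nabla\ph\|\lesssim1$. Apply
\eqref{sym} to $\psi$ and to $\nabla_1q_1\psi$. This gives
\begin{equation}\label{small}
\|\bq\Psi_k\|\le Cn^{-1},\qquad\|\bq\Psi_k\|_{12}\lesssim n^{-1/2},\qquad
\|\cM\chi\|\lesssim n^{-1/2}.
\end{equation}
It follows that $|\la O\ra|\lesssim n^{-3/2}$. Since
$\|G_\ell\|_\infty\le C\ell^{-3}$, it also follows that
\begin{equation}\label{cut}
\cG_{\ell,k}\lesssim\la\chi,G_\ell(x)\chi\ra+\ell^{-3}K^{-2}n^{-1}.
\end{equation}

\medskip

{\it Step 2. The Morawetz identity.} Expand $\omega(x_1-x_2)$ in plane waves.
This writes $O$ as a superposition, of total weight at most $CnK^2$, of
products of $k+2$ one-particle operators. Each factor is either $p$ or of the
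form $qPDPq$, with $\|D\|\le1$ and $D$ independent of time. Proposition
\ref{prop:hier} applies with $\Lambda\le C(K^3+n^4)\le CK^8$. The total error is
at most
\[
CnK^2\,n^9K^8\sqrt\delta+\negl\le Cn^{-3/2}.
\]
Using $\dot p+i[h,p]=0$, we conclude that
\begin{equation}\label{ident}
\begin{split}
\int_I\la\chi,i[-\Delta_1-\Delta_2,\cM]\chi\ra\,\rd t
\lesssim n^{-3/2}+\int_I\Big(&\big|\la\bq\Psi_k,[|\ph(x_1)|^2,\cM_K]\bq\Psi_k\ra\big|\\
&+\big|\la[Y_1,O]\ra\big|+k\big|\la[Y_N,O]\ra\big|\Big)\rd t .
\end{split}
\end{equation}
By \eqref{small}, the first integrand on the right is
$\lesssim\|\ph\|_\infty^2n^{-3/2}$. By \eqref{strich}, its integral is
$\lesssim n^{-3/2}$.

\medskip

{\it Step 3. The term with $Y_1$.} Let $Z=O\psi=\bq P_1P_2\cM\chi$. Then
$Z=q_2\Pi_kZ$, and (a) gives
\[
|\la[Y_1,O]\ra|\le2|\la Y_1q_2\Psi_k,Z\ra|+\negl .
\]
Let $P'$ be the cutoff at momentum $K'=\delta^{-4}$. Since
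$\|Y_1\|\le C\delta^{-3}$, inserting $P_1'$ in front of $q_2\Psi_k$ costs
$\lesssim\delta\le n^{-3/2}$.

Let $r\in\{2,3\}$ and $1/r+1/6+1/r^*=1$, so that $r^*=3$ or $r^*=2$. By
Bernstein's inequality and $\|\ph\|_3\le C$,
\[
\|Z\|_{L^2_XL^{r^*}_{x_1}}\le CK^{3/r-1}\|\cM\chi\|\lesssim K^{3/r-1}n^{-1/2}.
\]
The H\"older and Sobolev inequalities in $x_1$ now give
\[
|\la Y_1P_1'q_2\Psi_k,Z\ra|\lesssim
K^{3/r-1}n^{-1/2}\,\|\cY_r\nabla_1P_1'q_2\Psi_k\|+\negl .
\]
We commute $q_2$, and the $n$ projections of $\Pi_k$ that do not belong to
$\Pi_{k-n}$, through $\cY_r$. Then \eqref{sym} and Lemma \ref{lm:energy} iii)
bound the last norm by $\lesssim n^{-1/2}\|\cY_r\Psi_{k-n}\|+\negl$. For $r=3$
we use Lemma \ref{lm:energy} ii). For $r=2$ we use the definition of $y$. Thus
\[
\int_I|\la[Y_1,O]\ra|\,\rd t\lesssim n^{-3/2}+n^{-1}\min\{1,K^{1/2}y\}.
\]

\medskip

{\it Step 4. The term with $Y_N$.} By symmetry, we may relabel the particles
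and estimate $\la[Y_3,\bq\cM_K\bq\,p_3\Pi_{k-1}]\ra$. We have
$[Y_3,p_3]=q_3Y_3p_3-p_3Y_3q_3$. By (a), the expectation is therefore bounded by
\[
2\,\big\|\cM P_1P_2\bq q_3\Pi_{k-1}\psi\big\|\;
\big\|\bq\Pi_{k-1}Y_3p_3\psi\big\|+\negl .
\]
By \eqref{M} and \eqref{sym} with $d=2$, the first norm is $\lesssim n^{-1}$.
For the second norm we use \eqref{sym} with $d=2$ and with the $n-1$
projections that do not belong to $\Pi_{k-n}$. By (a) and \eqref{Yp}, it is at
most $Cn^{-1}\|\ph\|_\infty\|\cY_2\Psi_{k-n}\|+\negl$. Hence, by
\eqref{strich},
\[
k\int_I|\la[Y_N,O]\ra|\,\rd t\lesssim n^{-1}y+\negl .
\]
By Lemma \ref{lm:energy} ii), $y\lesssim\min\{1,K^{1/2}y\}$. The proposition
now follows from \eqref{M}--\eqref{ident}.
\end{proof}

\section{Proof of Proposition \ref{prop:stab}}\label{sec:stab}

We fix
\[
\ell=n^{-9/16},\qquad K=n^{7/8},\qquad\delta=K^{-70}.
\]
Let $I$ be any time interval of length one. We apply Proposition
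\ref{prop:mor} twice.

First we use it with $k=n$, with length $\delta$ in place of $\ell$, and with
cutoff $\delta^{-3/2}$ in place of $K$. Bounding the minimum by one, we get
$\int_I\cG_{\delta,n}\,\rd t\lesssim n^{-1}$. Lemma \ref{lm:dens},
\eqref{sym} and \eqref{strich} then give
\begin{equation}\label{first}
\int_I\|\cY_2^\delta\Psi_n\|^2\,\rd t\lesssim n^{-1}.
\end{equation}
By (a), the same bound holds for $\Psi_{2n}$.

Next we use Proposition \ref{prop:mor} with $k=2n$ and with the parameters
$\ell$ and $K$ fixed above. By \eqref{first}, $y\lesssim n^{-1/2}$. Since
$\ell^{-3}K^{-2}=K^{1/2}n^{-1/2}=n^{-1/16}$, we obtain the improved bound
\begin{equation}\label{second}
\int_I\cG_{\ell,2n}\,\rd t\lesssim n^{-1-1/16}.
\end{equation}

Write $\Psi=\Psi_{2n}$. By symmetry, $\Phi=\|\psi\|^2-\la p_1\Pi_{2n}\ra$. By
\eqref{sym},
\begin{equation}\label{qPhi}
(2n+1)\|q_1\Psi\|^2\le\Phi .
\end{equation}
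Apply Proposition \ref{prop:hier} to $O=p_1\Pi_{2n}$, with $\Lambda\le Cn^4$.
Using symmetry and (a), we find, for $t_0\le t_1$ in $I$,
\begin{equation}\label{dPhi}
\Phi(t_1)\le\Phi(t_0)+2(2n+1)\int_{t_0}^{t_1}
\big|\la q_1\Psi,Y_1^\delta p_1\Psi\ra\big|\,\rd t+Cn^{-1}.
\end{equation}

We split $Y^\delta=Y^\ell+(Y^\delta-Y^\ell)$. By \eqref{Yp} and Lemma
\ref{lm:dens},
\begin{equation}\label{low}
\big|\la q_1\Psi,Y_1^\ell p_1\Psi\ra\big|
\le C\|\ph\|_\infty^2\|q_1\Psi\|^2+C\cG_{\ell,2n}+\negl ,
\end{equation}
with $C$ independent of $L$.

For the other part, note that
$Y^\ell_\bx=e^{(\ell^2-\delta^2)\Delta}Y^\delta_\bx$. Hence
$\|Y_\bx^\delta-Y_\bx^\ell\|_{\dot H^{-1}}\le C\ell\,\cY_2^\delta$. We have
$p_1\Psi=\ph(x_1)\eta(X)$ with $|\eta(X)|\le\|\Psi(\cdot,X)\|$. Duality in
$x_1$ and (a) give
\begin{equation}\label{high}
\begin{split}
\big|\la q_1\Psi,(Y_1^\delta-Y_1^\ell)p_1\Psi\ra\big|
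&\le C\ell\,\|\nabla_1(\ov{\ph(x_1)}\,q_1\Psi)\|\,\|\cY_2^\delta\Psi\|+\negl\\
&\lesssim\ell\,\big(\|\ph\|_\infty+\|\nabla\ph\|_3\big)\|\cY_2^\delta\Psi\|
+\negl .
\end{split}
\end{equation}
By \eqref{strich} and \eqref{first}, the integral of \eqref{high} over $I$ is
$\lesssim\ell n^{-1/2}=n^{-1-1/16}$.

Combining \eqref{second}--\eqref{high}, we arrive at
\[
\Phi(t_1)\le\Phi(t_0)+C\int_{t_0}^{t_1}\|\ph_t\|_\infty^2\Phi(t)\,\rd t
+CL^{m_0}n^{-1/16}
\]
for a universal $m_0$. We sum over consecutive unit intervals and apply
Gronwall's lemma. Since $\int_\bR\|\ph_t\|_\infty^2\rd t\le C$, the proposition
follows. \qed

\appendix

\section{Properties of the scattering solution}\label{app}

\begin{lemma}\label{lm:scat}
Let $V:\bR^3\to[0,\infty]$ be even, with scattering length $a<\infty$. All
constants below are universal.
\begin{itemize}
\item[i)] The problem \eqref{scat} has a unique minimizer $w$. It is even and
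$0\le w\le1$. The function $f=1-w$ satisfies
\begin{equation}\label{EL}
\int2\nabla f\cdot\nabla h+Vfh=0
\end{equation}
for all $h\in\dot H^1$ with $\int V|h|^2<\infty$.
\item[ii)] $\mu=-2\Delta w$ is a nonnegative measure of mass $8\pi a$,
supported in the support of $V$, and $w=\mu*(8\pi|x|)^{-1}$.
\item[iii)] For $h\in H^1$, we have $\int|\nabla w|^2|h|^2\le4\|\nabla h\|^2$.
Moreover $|\nabla f_s|\le2|\nabla w|$.
\item[iv)] For $0<s\le1/2$, define $f_s$ and $S$ by \eqref{fs}, and let
$r=f_s-f$. Then
\begin{gather*}
|S|\le C(a/s)^3,\qquad\int|\nabla f_s|^2+Vf_s^2\le Ca,\\
\int|\nabla r|^2\le Cas,\qquad\int Vr^2\le Cas^2 .
\end{gather*}
\end{itemize}
\end{lemma}

\begin{proof}
i) The functional is strictly convex, coercive and lower semicontinuous on
$\dot H^1$. It does not increase if we take the real part of $w$ and truncate
it to $[0,1]$. Evenness follows from uniqueness, and \eqref{EL} is the
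Euler-Lagrange equation.

ii) Let $0\le h\in C_0^\infty$ and $t>0$. The competitor $\min\{w+th,1\}$ has no
more potential energy than $w$. Hence $\|\nabla(w+th)\|\ge\|\nabla w\|$, so
$\int\nabla w\cdot\nabla h\ge0$ and $\mu\ge0$. By \eqref{EL}, $\mu$ vanishes
outside the support of $V$.

Let $\vartheta_\rho=\vartheta(\cdot/\rho)$, where $\vartheta\in C_0^\infty$ is
radially decreasing and equals one on the unit ball. Taking
$h=f\vartheta_\rho$ in \eqref{EL}, we find
\[
\int\vartheta_\rho\,\rd\mu=\int\big(2|\nabla f|^2+Vf^2\big)\vartheta_\rho
-2\int w\nabla f\cdot\nabla\vartheta_\rho .
\]
The last term is bounded by $C\|w\|_{L^6(|x|>\rho)}\|\nabla f\|$, which tends
to zero as $\rho\to\infty$. Hence $\mu(\bR^3)=8\pi a$. The formula for $w$
follows from Liouville's theorem.

iii) By density we may assume that $h\in C_0^\infty$ is real. Since $\mu\ge0$
and $fh^2\ge0$,
\[
0\le\int\nabla w\cdot\nabla(fh^2)
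=-\int|\nabla w|^2h^2+2\int fh\,\nabla w\cdot\nabla h .
\]
The Schwarz inequality gives the first claim. The second is immediate from
\eqref{fs}.

iv) Approximate $\min\{w,s\}$ in $\dot H^1$ by test functions bounded by $s$.
Then ii) gives
\[
2\int_{w\le s}|\nabla w|^2=2\int\nabla w\cdot\nabla\min\{w,s\}\le8\pi as .
\]
By Sobolev's inequality, $s^2|S|^{1/3}\le\|\min\{w,s\}\|_6^2\le Cas$.

Outside $S$ we have $r=w$, and on $S$ we have $r=sf/(1-s)$. Hence
$0\le r\le2sf$ everywhere, and
$\int|\nabla r|^2\le4\pi as+4s^2\|\nabla w\|^2$. The remaining bounds follow
from $f_s\le2f$ and $\int2|\nabla f|^2+Vf^2=8\pi a$.
\end{proof}

\end{document}
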